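\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Tc}{\mathcal T}
\newcommand{\ee}{{\rm e}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\chr}{\operatorname{char}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Units of integral group rings]{Nontrivial units in integral group rings of torsion-free groups}
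\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct units of group rings by cutting the dual of an abelian normal subgroup into invariant pieces.
Our main result is that Higman's unit conjecture of 1940 is false in its original form, with integer coefficients.
We give an explicit unit in the integral group ring of the Hantzsche--Wendt group, and this unit remains nontrivial over every nonzero ring.
The same method gives nontrivial units, over $\ZZ$ and over every field, for a larger class of torsion-free groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study units of group rings by means of the action of a group on the dual of an abelian normal subgroup.
There are two main results:

1. an explicit nontrivial unit in $\ZZ[P]$, where $P$ is the torsion-free Hantzsche--Wendt group, which disproves Higman's unit conjecture (Theorem~\ref{main}, Corollaries \ref{higman} and~\ref{big});

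2. a condition on a torsion-free group that forces nontrivial units over $\ZZ$ and over every field, and that also holds for groups not containing $P$ (Theorem~\ref{general}, Example~\ref{cyclic}).

Let us recall the background.
A unit of a group ring $R[G]$ is \emph{trivial} if it equals $cg$ with $c\in R^\times$ and $g\in G$.
Higman conjectured in his thesis \cite{Hi40a} that all units of $\ZZ[G]$ are trivial when $G$ is torsion-free, and he proved this for locally indicable groups \cite{Hi40b}.
The version with coefficients in a field became widely known through \cite{Ka70}.
Both versions hold for groups with the unique product property, and Promislow \cite{Pr88} showed that this property fails for
\begin{equation}\label{P}
P:=\langle a,b\mid ba^2b^{-1}=a^{-2},\ ab^2a^{-1}=b^{-2}\rangle .
\end{equation}
Gardam \cite{Ga21} found a nontrivial unit in $\FF_2[P]$.
Murray \cite{Mu21} then found units in $\FF_p[P]$ for every prime $p$, with supports that grow with $p$, and Gardam \cite{Ga23} obtained one in $\CC[P]$ whose coefficients involve eighth roots of unity.
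More recently, a torsion-free group $G$ for which $\FF_2[G]$ has zero divisors was announced in \cite{OA26}.
None of these results decides the case that Higman asked about, and we know of no earlier counterexample over $\ZZ$ or over $\QQ$.

Our counterexample is as follows. Put $[u,w]:=uwu^{-1}w^{-1}$, denote by $\Phi_d$ the $d$th cyclotomic polynomial, and let
$$f_0(T):=\frac{T^4\,\Phi_{39}(T)}{\Phi_{21}(T)\,\Phi_{33}(T)}.$$
In a ring of fractions of $\ZZ[P]$ one can form the element
\begin{equation}\label{unit}
u:=\Bigl[\Bigl[\bigl[(1-b)a^{6006}(1-b)^{-1},\ (1-a)b^{6006}(1-a)^{-1}\bigr],\ f_0(a)\Bigr],\ f_0(b)\Bigr].
\end{equation}
We prove that all denominators cancel in both $u$ and $u^{-1}$, and that $u$ is nontrivial modulo every prime.
No machine computation is involved.

A similar point of view appears in the work of I.~Belti\c t\u a and D.~Belti\c t\u a \cite{BB15} on solvable Lie groups.
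They filter a dual dynamical system by open invariant sets, in such a way that each piece is a pullback of a bundle of isotropy groups, and they study its algebra one piece at a time.
We work with discrete groups and Laurent polynomials.
Isotropy groups supply units over an open piece, and our task is to extend such units across the remaining pieces.
The theorems of \cite{BB15} concern $C^*$-algebras and are not used in our proofs.

Two of our ideas have earlier sources.
Inverting the polynomials in $a^2$ and $b^2$ and writing units as products of linear factors is the approach of Craven and Pappas \cite{CP13}, who used it to exclude short units; it is related to Cohn's free products of skew fields \cite{Co60}.
Absorbing denominators into a sufficiently deep congruence subgroup is a familiar device from localization methods in algebraic $K$-theory \cite{Su77}, \cite{Ba91}.

\subsection*{Commutators remove poles}
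We describe the method informally for the group~$P$.
The elements $x=a^2$ and $y=b^2$ generate a normal subgroup $\ZZ^2$, and $P$ acts on the dual torus by inverting coordinates.
Thus the set on which one coordinate is a primitive $d$th root of unity is invariant.
Away from finitely many of these sets there are many units, such as $1-a$, $1-b$, $f_0(a)$ and $f_0(b)$.
To extend across the sets that were removed, we use the following principle:
\emph{if one unit is congruent to $1$ along an invariant set, to an order that is large compared with the poles of a second unit, then their commutator has no pole along that set.}

At first this looks circular, since a unit that removes one pole brings poles of its own.
Two facts break the circle.
First, the innermost commutator in \eqref{unit}, formed from $x^N$ and $y^N$, is congruent to $1$ along the sets where $x$ or $y$ is an $N$th root of unity other than $1$.
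Its only poles lie on $x=1$ and $y=1$, and their orders are bounded \emph{independently of $N$}.
Second, there are units $f(a)$ that are congruent to $1$ to any prescribed order along $x=1$, at the cost of \emph{simple} zeros and poles at other roots of unity.
We can therefore choose $f$ first and $N$ afterwards.

\subsection*{Structure of the paper}
Section~\ref{Sect2} introduces the rings attached to the invariant pieces and proves the above principle.
In Section~\ref{Sect3} we construct the units that come from isotropy groups.
Section~\ref{Sect4} contains the counterexample and its consequences for the group $\ZZ[P]^\times$.
The general criterion and further examples are in Section~\ref{Sect5}.

\section{Preliminaries on dual dynamical systems}\label{Sect2}

\subsection{Basic notation}
\emph{In the whole paper, $R$ is either $\ZZ$ or a field, and $k$ is its field of fractions.
In this section and the next one, $G$ is a group and $M\subseteq G$ is a free abelian subgroup with a basis $x_1,\dots,x_n$ such that $gx_ig^{-1}\in\{x_i,x_i^{-1}\}$ for all $g\in G$ and all $i$.}

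The Laurent polynomial ring $R[M]$ is a unique factorization domain, with field of fractions $F:=k(x_1,\dots,x_n)$.
Conjugation defines an action $\varphi\mapsto{}^g\varphi$ of $G$ on $F$, which factors through a finite group.
Fix a set $\Tc\ni1$ of representatives for $G/M$.
Then $R[G]=\bigoplus_{t\in\Tc}R[M]t$, and
$$(\varphi t)(\psi t')=(\varphi\cdot{}^t\psi\cdot\mu)\,t''\quad\text{if }tt'=\mu t''\text{ with }\mu\in M,\ t''\in\Tc.$$
The same formula defines the crossed product
$$\Ac:=\bigoplus_{t\in\Tc}Ft\supseteq R[G].$$
By the \emph{coefficients} of an element of $\Ac$ we mean its components in $F$.
Every element of $\Ac$ can be written as $\varphi^{-1}\alpha$ with $\alpha\in R[G]$ and with $0\ne\varphi\in R[M]$ invariant under $G$, hence central.
In particular, if $R[G]$ is a domain, then so is $\Ac$.

\subsection{Reduction to invariant pieces}
Let $N\ge1$ be an integer that is nonzero in $k$, and put
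$$\Pc_N:=\{\Phi_d(x_i)\mid d\text{ divides }N,\ 1\le i\le n\},\qquad
\Delta:=\prod_{\pi\in\Pc_N}\pi=\prod_{i=1}^n(x_i^N-1).$$
The elements of $\Pc_N$ are pairwise coprime in $R[M]$.
The roots of a cyclotomic polynomial are stable under inversion, so $G$ multiplies each $\pi\in\Pc_N$ by units of $R[M]$.
We therefore have subrings of $\Ac$,
$$\Bc_N:=\bigoplus_{t\in\Tc}R[M][\Delta^{-1}]\,t,\qquad
\Oc_\pi:=\bigoplus_{t\in\Tc}R[M][(\Delta/\pi)^{-1}]\,t\quad(\pi\in\Pc_N),$$
and $\pi^j\Oc_\pi=\Oc_\pi\pi^j$ for all $j\in\ZZ$.
For $\alpha\in\Bc_N$ let
$$v_\pi(\alpha):=\sup\{j\in\ZZ\mid\alpha\in\pi^j\Oc_\pi\}.$$
This is finite if $\alpha\ne0$, and it is $0$ if $\alpha\in R\setminus\{0\}$. Moreover
\begin{equation}\label{val}
v_\pi(\alpha\beta)\ge v_\pi(\alpha)+v_\pi(\beta),\qquad
v_\pi(\alpha+\beta)\ge\min\{v_\pi(\alpha),v_\pi(\beta)\}.
\end{equation}

\begin{remark}
For $R=\ZZ$, the zero sets of the polynomials $\pi\in\Pc_N$ are closed invariant subsets of the dynamical system $(G,\widehat M)$.
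The ring $\Bc_N$ is the algebraic counterpart of the reduction of this system to the open set $\{\Delta\ne0\}$.
The ring $\Oc_\pi$ corresponds to the larger open set obtained by putting back one piece.
\end{remark}

\begin{definition}
Let $\pi\in\Pc_N$. The \emph{defect} of $w\in\Bc_N^\times$ along $\pi$ is
$$\ell_\pi(w):=-v_\pi(w)-v_\pi(w^{-1}).$$
For every integer $j\ge0$ we put
$$K_\pi(j):=\{u\in\Bc_N^\times\mid v_\pi(u-1)\ge j,\ v_\pi(u^{-1}-1)\ge j\}.$$
\end{definition}

Thus $K_\pi(0)=\Oc_\pi^\times$, and $K_\pi(j)$ is the kernel of the reduction of this group modulo the two-sided ideal $\pi^j\Oc_\pi$.
In particular, $K_\pi(j)$ is a normal subgroup of $K_\pi(0)$.

\begin{lemma}\label{comm}
For $\pi\in\Pc_N$ and $u,w\in\Bc_N^\times$ the following assertions hold:
\begin{enumerate}[(i)]
\item\label{comm1} One has $\ell_\pi(w^{-1})=\ell_\pi(w)\ge0$ and $\ell_\pi(uw)\le\ell_\pi(u)+\ell_\pi(w)$, and $\ell_\pi$ vanishes on $K_\pi(0)$.
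\item\label{comm2} If $u\in K_\pi(j)$ and $\ell_\pi(w)\le l\le j$, then $wuw^{-1}$, $[w,u]$ and $[u,w]$ belong to $K_\pi(j-l)$.
\item\label{comm3} If $u\in K_\pi(1)$ and $\ell_\pi(w)\le2$, then $\ell_\pi([w,u])=\ell_\pi([u,w])\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion~\eqref{comm1} follows from \eqref{val} and $v_\pi(1)=0$.
If $u\in K_\pi(j)$, then
\begin{equation}\label{conj}
v_\pi(wu^{\pm1}w^{-1}-1)=v_\pi\bigl(w(u^{\pm1}-1)w^{-1}\bigr)\ge j-\ell_\pi(w).
\end{equation}
This gives Assertion~\eqref{comm2}, because $[w,u]=(wuw^{-1})u^{-1}$ and $[u,w]=[w,u]^{-1}$.
In the situation of Assertion~\eqref{comm3}, the estimate \eqref{conj} yields $v_\pi(wu^{\pm1}w^{-1})\ge-1$.
Hence $\ell_\pi(wuw^{-1})\le2$, while $\ell_\pi(u)=0$.
\end{proof}

\begin{lemma}\label{glue}
If $u\in K_\pi(0)$ for every $\pi\in\Pc_N$, then $u\in R[G]^\times$.
\end{lemma}

\begin{proof}
Write any coefficient of $u$ or of $u^{-1}$ as a fraction in lowest terms over $R[M]$.
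A prime factor of the denominator would divide $\Delta/\pi$ for every $\pi\in\Pc_N$.
There is no such prime, since the elements of $\Pc_N$ are pairwise coprime.
Thus $u^{\pm1}\in R[G]$.
\end{proof}

\section{Units from isotropy groups}\label{Sect3}

Let $g\in G$ satisfy $g^m=x_i$ for some $m\ge1$ and some $i$.
Then $g$ lies in every isotropy group of the action of $G$ on the circle dual to $\langle x_i\rangle$, so it generates a bundle of abelian groups over that circle.
On the algebraic side, every nonzero polynomial in $T$ divides a nonzero polynomial in $T^m$.
Hence $T\mapsto g$ extends to an embedding $f\mapsto f(g)$ of the field $k(T)$ into $\Ac$, whose image we denote by $k(g)$.
We now single out the elements of these fields that we need.

\begin{definition}\label{flat}
A rational function $f\in\QQ(T)$ is \emph{$(m,r)$-flat} if it satisfies the following conditions:
\begin{enumerate}
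\item One has $f=T^e\prod_{d\in D}\Phi_d(T)^{\varepsilon_d}$, where $e\in\ZZ$, $\varepsilon_d\in\{1,-1\}$, and $D$ is a finite set of integers that are greater than $1$ and prime to $m$.
\item The function $f-1$ vanishes to order at least $r$ at every complex $m$th root of unity.
\end{enumerate}
Any positive common multiple of the elements of $D$ is called a \emph{level} of $f$.
\end{definition}

Such a function is a quotient of monic integer polynomials, so it has a nonzero image in $k(T)$ for every field $k$.

\begin{lemma}\label{blocks}
Let $g^m=x_i$ and let $f$ be $(m,r)$-flat of level $N$, where $N\ne0$ in $k$.
Then $1-g$ and $f(g)$ are units of $\Bc_N$, and the following assertions hold for $\pi\in\Pc_N$:
\begin{enumerate}[(i)]
\item If $\pi=x_i-1$, then $x_i^N\in K_\pi(1)$, $\ell_\pi(1-g)\le1$ and $f(g)\in K_\pi(r)$.
\item If $\pi=\Phi_d(x_i)$ with $d>1$, then $x_i^N\in K_\pi(1)$, $1-g\in K_\pi(0)$ and $\ell_\pi(f(g))\le1$.
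\item If $\pi=\Phi_d(x_j)$ with $j\ne i$, then $x_i^N$, $1-g$ and $f(g)$ belong to $K_\pi(0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The statements on $x_i^N$ are clear.
Let $d$ be a divisor of $N$ that is prime to $m$, possibly $d=1$.
Then $\Phi_d(T)$ divides $\Phi_d(T^m)$ in $\ZZ[T]$, so that
$$\Phi_d(g)\in R[G],\qquad \Phi_d(g)^{-1}\in\Phi_d(x_i)^{-1}R[G].$$
Therefore $\Phi_d(g)$ is a unit of $\Bc_N$, its defect along $\Phi_d(x_i)$ is at most $1$, and it lies in $K_\pi(0)$ for all other $\pi\in\Pc_N$.
By Lemma~\ref{comm}\eqref{comm1} this proves all the statements, except that for $\pi=x_i-1$ it only gives $f(g)\in K_\pi(0)$.

To finish, write $f=p_1/p_2$, where $p_1$ and $p_2$ are products of factors $T$ and $\Phi_d$ with $d\in D$.
By flatness, the monic polynomial $(T^m-1)^r$ divides $p_1-p_2$ in $\CC[T]$, hence in $\ZZ[T]$.
For $\pi=x_i-1$ we obtain $f(g)-1=(p_1(g)-p_2(g))p_2(g)^{-1}\in\pi^r\Oc_\pi$, and so $f(g)\in K_\pi(r)$.
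\end{proof}

\begin{lemma}\label{f0}
The function $f_0=T^4\Phi_{39}/(\Phi_{21}\Phi_{33})$ is $(2,4)$-flat of level $3003$.
For every field $k$, its image in $k(T)$ does not belong to $k(T^2)$.
\end{lemma}

\begin{proof}
Put $\Psi(T):=T^{-1}+1+T$.
For primes $q\ne3$ one has $\Psi(T^q)=T^{-q}\Phi_3(T)\Phi_{3q}(T)$, hence
$$f_0(T)=\frac{\Psi(T)\,\Psi(T^{13})}{\Psi(T^7)\,\Psi(T^{11})}.$$
For odd $s$ and $T=\pm\ee^{z}$ we have
$$\Psi(T^s)=1\pm2\cosh(sz)=(1\pm2)\bigl(1+c_\pm s^2z^2+O(z^4)\bigr),$$
where $c_+=1/3$ and $c_-=1$.
Since $1^2+13^2=7^2+11^2$, it follows that $f_0(\pm\ee^z)=1+O(z^4)$.
This proves flatness, and $3003=3\cdot7\cdot11\cdot13$ is a level.

Now let $\bar k$ be an algebraic closure of $k$ and let $p:=\chr k$.
The roots of $\Phi_d$ in $\bar k$ are the roots of unity of order $d'$, where $d'$ is obtained from $d$ by removing all factors $p$ (so $d'=d$ if $p=0$).
For $d=39,21,33$ the three numbers $d'$ are odd and distinct, whatever $p$ is.
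Hence $f_0$ vanishes at any root $\zeta\in\bar k$ of $\Phi_{39}$.
If $p\ne2$, then $-\zeta$ has even order, so $f_0(-\zeta)\ne0$ and $f_0\notin k(T^2)$.
If $p=2$, then $\zeta$ is a simple zero, whereas all elements of $k(T^2)$ are squares in $\bar k(T)$.
\end{proof}

The next result is needed only in Section~\ref{Sect5}.
It relies on Prouhet's partition of consecutive integers into two sets with equal power sums \cite{Pro51}.

\begin{proposition}\label{prouhet}
Let $m\ge2$ be even, let $r\ge1$, and let $k$ be a field.
There is an $(m,r)$-flat function $f$, with a level $N>1$ that is nonzero in $k$, whose image in $k(T)$ does not belong to $k(T^2)$.
\end{proposition}

\begin{proof}
Choose a prime $q\ne\chr k$ that does not divide $m$.
Let $Q$ be a positive multiple of $qm\cdot(2^r)!$, and also of $\chr k$ if the latter is positive.
The numbers $s_j:=1+jQ$, $0\le j<2^r$, are prime to $Q$.
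They are pairwise coprime, since a common prime factor of two of them divides $(j-j')Q$, hence divides $Q$.

Define signs $\epsilon_j$ by $\prod_{h=0}^{r-1}(1-X^{2^h})=\sum_j\epsilon_jX^j$.
This polynomial vanishes to order $r$ at $X=1$, so
\begin{equation}\label{sums}
\sum_j\epsilon_js_j^h=0\qquad(0\le h<r).
\end{equation}
Put
$$f(T):=\prod_j\Phi_q(T^{s_j})^{\epsilon_j}=\prod_j\ \prod_{d\mid s_j,\ d>1}\Phi_{qd}(T)^{\epsilon_j},$$
where the factors $\Phi_q(T)$ have cancelled by \eqref{sums} with $h=0$.
The indices $qd$ on the right are distinct, prime to $m$ and nonzero in $k$, and there is at least one of them.
Let $N$ be their least common multiple.

If $\zeta\in\CC$ and $\zeta^m=1$, then $\zeta^{s_j}=\zeta$ and $\Phi_q(\zeta)\ne0$.
Writing $\Phi_q(\zeta\ee^z)=\exp(\sum_{h\ge0}c_hz^h)$ near $z=0$, we obtain from \eqref{sums}
$$f(\zeta\ee^z)=\exp\Bigl(\sum_{h\ge0}c_hz^h\sum_j\epsilon_js_j^h\Bigr)=1+O(z^r).$$
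So $f$ is $(m,r)$-flat.
Over $\bar k$ the function $f$ has at least one zero or pole in $\bar k^\times$, and all of these are simple and lie at roots of unity of odd order.
As in Lemma~\ref{f0}, this excludes $f\in k(T^2)$.
\end{proof}

\section{Application to the Hantzsche--Wendt group}\label{Sect4}

In this section $G=P$ is the group \eqref{P}, and $x:=a^2$, $y:=b^2$.
The presentation exhibits $P$ as the free product of the two Klein bottle groups
$$\langle a,y\mid aya^{-1}=y^{-1}\rangle\quad\text{and}\quad\langle b,x\mid bxb^{-1}=x^{-1}\rangle,$$
amalgamated along their common subgroup $M:=\langle x,y\rangle\simeq\ZZ^2$ of index two.
Hence $P$ is torsion-free, the setting of Section~\ref{Sect2} applies, and $P/M$ is the infinite dihedral group.
We take for $\Tc$ the set of alternating \emph{words} $1,a,b,ab,ba,aba,\dots$.
The \emph{degree} of a nonzero element of $\Ac$ is the greatest length of a word that occurs in it with nonzero coefficient.

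Consider the quaternion algebras $D_a:=F\oplus Fa$ and $D_b:=F\oplus Fb$ inside $\Ac$.
The reduced norm of $D_b$ is the multiplicative map
$$\Nm(\varphi+\psi b):=(\varphi+\psi b)({}^b\varphi-\psi b)=\varphi\cdot{}^b\varphi-y\,\psi\cdot{}^b\psi .$$
The two terms on the right, when nonzero, have respectively even and odd order at $y=0$.
So $\Nm$ vanishes only at $0$, and $D_b$ is a skew field. The same holds for $D_a$.

An element of $D_a\setminus F$ or of $D_b\setminus F$ will be called a \emph{letter} of type $a$ or $b$, respectively.
A letter is \emph{mixed} if both of its coefficients are nonzero.
A \emph{reduced product} is a product $e_1\cdots e_s$ of $s\ge1$ letters whose types alternate.
The following lemma is essentially known (see \cite{Co60} and \cite{CP13}), and we include its short proof.
Its last assertion is used only in Corollary~\ref{big}.

\begin{lemma}\label{normal}
For every field $k$ the following assertions hold in $\Ac$:
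\begin{enumerate}[(i)]
\item\label{normal1} A reduced product of $s$ letters has degree $s$. The only word of length $s$ that occurs in it is the one spelled by the types of its letters.
\item\label{normal2} If two reduced products $e_1\cdots e_s$ and $e'_1\cdots e'_{s'}$ are equal, then $s=s'$ and $e'_j\in F^\times e_jF^\times$ for all $j$.
\item\label{normal3} A reduced product that contains a mixed letter does not belong to $F^\times P$.
\item\label{normal4} Every unit of $\Ac$ either lies in $F^\times$ or is a reduced product.
\end{enumerate}
\end{lemma}

\begin{proof}
When a reduced product is expanded, exactly one term involves $s$ factors $a$ or $b$. Its coefficient is nonzero, and all other terms have smaller degree. This proves Assertion~\eqref{normal1}.

In Assertion~\eqref{normal2}, the lengths and the types agree by \eqref{normal1}.
If $(e'_1)^{-1}e_1$ were not in $F$, then $(e'_s)^{-1}\cdots(e'_2)^{-1}\bigl((e'_1)^{-1}e_1\bigr)e_2\cdots e_s$ would be a reduced product equal to $1$, contrary to \eqref{normal1}.
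So $(e_1')^{-1}e_1\in F^\times$. We absorb this element into $e_2$ and use induction.

An element of $F^\times P$ either lies in $F$ or is a reduced product of letters from $F^\times a\cup F^\times b$.
Thus Assertion~\eqref{normal3} follows from \eqref{normal1} and \eqref{normal2}.

For Assertion~\eqref{normal4}, let $u$ be a unit of degree $s\ge1$. Then $u^{-1}$ has degree $s'\ge1$.
Let $t$ and $t'$ be words of lengths $s$ and $s'$ that occur in $u$ and $u^{-1}$, respectively.
If $tt'$ were alternating, it would occur in $uu^{-1}=1$, since no other pair of words could contribute to it.
So $t$ ends with the first symbol of $t'$, say $a$. In particular, $t=t_0a$ is the only word of length $s$ that occurs in $u$.
We can therefore write $u=t_0e+\sum_{t_1}t_1e_{t_1}$, where $e\in D_a^\times$, $e_{t_1}\in D_a$, and $t_1$ runs over the words of length at most $s-2$ that do not end with $a$.
Then $ue^{-1}$ has degree at most $s-1$.
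By induction, $u$ is a product of elements of $D_a^\times\cup D_b^\times$, and a shortest such product is reduced.
\end{proof}

For $j\in\ZZ$ we put
\begin{equation}\label{xieta}
\begin{aligned}
\xi_j&:=(1-b)x^j(1-b)^{-1}=\frac{x^j-yx^{-j}}{1-y}+\frac{x^j-x^{-j}}{1-y}\,b,\\
\eta_j&:=(1-a)y^j(1-a)^{-1}=\frac{y^j-xy^{-j}}{1-x}+\frac{y^j-y^{-j}}{1-x}\,a.
\end{aligned}
\end{equation}
Here we used $(1-b)^{-1}=(1+b)/(1-y)$ and $(1-a)^{-1}=(1+a)/(1-x)$.
If $j\ne0$, these are mixed letters over every field.

\begin{theorem}\label{main}
Let $f$ be a $(2,4)$-flat function of level $N$, and define, with $R=\ZZ$,
$$u_{f,N}:=\bigl[\bigl[[\xi_N,\eta_N],f(a)\bigr],f(b)\bigr]\in\Bc_N^\times.$$
Then the following assertions hold:
\begin{enumerate}[(i)]
\item\label{main1} The element $u_{f,N}$ is a unit of $\ZZ[P]$.
\item\label{main2} If $k$ is a field such that the image of $f$ in $k(T)$ does not belong to $k(T^2)$, then the image of $u_{f,N}$ in $k[P]$ is a nontrivial unit.
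\end{enumerate}
\end{theorem}

\begin{proof}
We write $\xi:=\xi_N$, $\eta:=\eta_N$, $A:=[\xi,\eta]$, $B:=[A,f(a)]$ and $u:=u_{f,N}=[B,f(b)]$.

\eqref{main1}
The following table records the behaviour of these elements along every $\pi\in\Pc_N$.
Here $d$ runs over the divisors of $N$ greater than $1$.
An entry $K(j)$ means membership in $K_\pi(j)$, and an entry $\ell\le j$ is a bound for $\ell_\pi$.
$$
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|cccc}
\pi & x-1 & \Phi_d(x) & y-1 & \Phi_d(y)\\ \hline
\xi & K(1) & K(1) & \ell\le2 & K(0)\\
\eta & \ell\le2 & K(0) & K(1) & K(1)\\
f(a) & K(4) & \ell\le1 & K(0) & K(0)\\
f(b) & K(0) & K(0) & K(4) & \ell\le1\\ \hline
A=[\xi,\eta] & \ell\le2 & K(1) & \ell\le2 & K(1)\\
B=[A,f(a)] & K(2) & K(0) & \ell\le4 & K(1)\\
u=[B,f(b)] & K(2) & K(0) & K(0) & K(0)
\end{array}
$$
The first four rows follow from Lemma~\ref{blocks} and Lemma~\ref{comm}\eqref{comm1}--\eqref{comm2}.
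The two bounds $\ell\le2$ for $A$ are instances of Lemma~\ref{comm}\eqref{comm3}.
The bound $\ell\le4$ for $B$ holds because $\ell_\pi(B)\le2\ell_\pi(A)+2\ell_\pi(f(a))$.
Each remaining entry is obtained by applying Lemma~\ref{comm}\eqref{comm2} to the two relevant entries in the same column.
By the last row and Lemma~\ref{glue}, we have $u\in\ZZ[P]^\times$.

\eqref{main2}
The polynomial $\Delta$ is nonzero over every field.
So the map $\ZZ[P]\to k[P]$ extends to a ring homomorphism from $\Bc_N$ into the ring $\Ac$ formed over $k$, whatever $\chr k$ is.
We compute in the latter ring.

By hypothesis, $f(a)=\varphi+\psi a$ with $\varphi,\psi\in k(x)$ and $\psi\ne0$.
Thus $f(a)$ is a letter, and so is $f(b)$.
Since $x$ is central in $D_a$, we have $\eta^{-1}f(a)\eta=\varphi+\psi\,\eta^{-1}a\eta$.
The square of $\eta^{-1}a\eta$ is $x$, which is not a square in $F$.
Hence $\eta^{-1}f(a)\eta$ is a letter of type $a$, and
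$$B=\xi\cdot\eta\cdot\xi^{-1}\cdot\bigl(\eta^{-1}f(a)\eta\bigr)\cdot\xi\cdot\eta^{-1}\cdot\xi^{-1}\cdot f(a)^{-1}$$
is a reduced product.
Write $B=\xi C$, where $C$ is the product of the last seven letters. Then
\begin{equation}\label{shape}
u=\xi_N\cdot Y_N\cdot\bigl(f(b)\xi_N\bigr)^{-1},\qquad Y_N:=Cf(b)C^{-1},
\end{equation}
and $Y_N$ is a reduced product of fifteen letters, the first and the last having type $a$.

We claim that
\begin{equation}\label{junction}
\xi_if(b)^{\pm1}\xi_j\ \text{ is a letter of type $b$ for all }i,j\in\ZZ.
\end{equation}
Indeed, the three factors lie in the ring $k(y)[x^{\pm1}]\oplus k(y)[x^{\pm1}]b$.
Setting $x=1$ defines a homomorphism of this ring onto $k(b)$, which sends every $\xi_j$ to $1$ by \eqref{xieta}.
The product is thus sent to $f(b)^{\pm1}\notin k(y)$, so its coefficient at $b$ is nonzero.

It follows that \eqref{shape} expresses $u$ as a reduced product of seventeen letters.
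The first of them is mixed, so $u\notin F^\times P$ by Lemma~\ref{normal}\eqref{normal3}.
In particular, $u$ is not a trivial unit.
\end{proof}

\begin{corollary}\label{higman}
The element \eqref{unit} is a nontrivial unit of $\ZZ[P]$, so Higman's unit conjecture is false.
Its image in $\Lambda[P]$ is a nontrivial unit for every nonzero unital ring $\Lambda$.
\end{corollary}

\begin{proof}
This element is $u_{f_0,3003}$.
By Lemma~\ref{f0} and Theorem~\ref{main} it is a unit of $\ZZ[P]$, and for every prime $p$ at least two of its integer coefficients are not divisible by $p$.
It suffices to take $p$ such that $p\ZZ$ contains the kernel of $\ZZ\to\Lambda$.
\end{proof}

Gardam \cite{Ga21} proved that $\FF_2[P]^\times$ contains nonabelian free groups and is not finitely generated.
We obtain the same properties over the integers.

\begin{corollary}\label{big}
The following assertions hold:
\begin{enumerate}[(i)]
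\item\label{big1} The units $u_{f_0,N}$, where $N$ runs over the positive multiples of $3003$, freely generate a free subgroup of $\ZZ[P]^\times$.
Every element of this subgroup other than $1$ maps to a nontrivial unit of $k[P]$, for every field $k$.
\item\label{big2} The group $\ZZ[P]^\times$ is not finitely generated.
\end{enumerate}
\end{corollary}

\begin{proof}
\eqref{big1}
Work over $k$, and substitute \eqref{shape} into a nonempty freely reduced word in these units.
Between two consecutive factors $Y_N^{\pm1}$ and $Y_{N'}^{\pm1}$ there stands either $\xi_{-N}f_0(b)^{\pm1}\xi_{N'}$, or $\xi_{N'-N}$ with $N'\ne N$.
These elements, as well as those at the two ends, are letters of type $b$ by \eqref{xieta} and \eqref{junction}.
We thus get a reduced product that contains a mixed letter $\eta_N$, and Lemma~\ref{normal}\eqref{normal3} applies.

\eqref{big2}
Take $k=\QQ$.
For $d\ge1$ let $E_d$ be the group of all $e\in D_b^\times$ for which $\Nm(e)$ has even order at the prime $\Phi_d(y)$.
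It contains $F^\times$.
Let $\Gamma_d$ be the subgroup of $\Ac^\times$ generated by $D_a^\times$ and $E_d$.
By Lemma~\ref{normal}\eqref{normal4}, a finitely generated subgroup of $\Ac^\times$ is contained in $\Gamma_d$ for all but finitely many $d$.
Every element of $\Gamma_d\setminus F$ is a reduced product whose letters of type $b$ lie in $E_d$.
By Lemma~\ref{normal}\eqref{normal2}, all of its expressions as a reduced product then have this property.

For odd $s\ge1$ let $f_s(T):=f_0(T^s)$.
The polynomials $\Phi_{39}(T^s)$, $\Phi_{21}(T^s)$ and $\Phi_{33}(T^s)$ have simple roots, no two of them have a common root, and the orders of their roots are odd, greater than $1$, and divide $3003s$.
The map $T\mapsto T^s$ fixes $\pm1$.
Hence $f_s$ is $(2,4)$-flat of level $3003s$, and $f_s\notin\QQ(T^2)$.
The reduced product \eqref{shape} for the unit $u_{f_s,3003s}$ contains the letter $f_s(b)$.
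Its norm $f_s(b)f_s(-b)=f_0(y^s)$ has order $1$ at $\Phi_{39s}(y)$.
Therefore $\ZZ[P]^\times$ is not contained in $\Gamma_{39s}$ for any odd $s$.
\end{proof}

\section{On other torsion-free groups with nontrivial units}\label{Sect5}

The cancellation of denominators in Theorem~\ref{main} used little about $P$.
The dihedral quotient was needed only to see that the result is nontrivial.
We now replace that step by a general argument, at the price of losing the explicit formula.

\begin{theorem}\label{general}
Let $G$ be a torsion-free group.
Assume that there are integers $m,n\ge1$ and elements $g_1,\dots,g_n\in G\setminus\{1\}$ satisfying the following conditions:
\begin{enumerate}
\item For all $i$ and $j$ one has $g_jg_i^mg_j^{-1}\in\{g_i^m,g_i^{-m}\}$.
\item For every $i$ there is $j$ with $g_jg_i^mg_j^{-1}=g_i^{-m}$.
\end{enumerate}
Then $R[G]$ has a nontrivial unit, both for $R=\ZZ$ and for every field $R$.
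\end{theorem}

The proof requires two reductions and two lemmas.

First, we may assume that $R[G]$ is a domain, by a standard argument (see \cite[Ch.~13]{Pa77}).
By Connell's theorem \cite{Con63}, the group algebra over a field of a group without nontrivial finite normal subgroups is a prime ring.
So if $\alpha\beta=0$ with nonzero $\alpha,\beta\in R[G]$, then $\nu:=\beta g\alpha\ne0$ for some $g\in G$, and $\nu^2=0$.
If the unit $1+\nu$ were trivial, then $\nu$ would lie in the group ring of a torsion-free cyclic group, which is a domain. So $1+\nu$ is nontrivial.

Second, we may assume that $m$ is even, by doubling it.
Draw an arrow $i\to j$ whenever $g_j$ inverts $g_i^m$.
There are no loops and an arrow leaves every vertex, so there is an oriented cycle.
A shortest one has no further arrows between its vertices.
We keep only these vertices, number them modulo $n\ge2$, and replace $G$ by the subgroup generated by the corresponding elements.
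With $x_i:=g_i^m$ we then have
$$g_jx_ig_j^{-1}=\begin{cases}x_i^{-1}&\text{if }j=i+1,\\ x_i&\text{otherwise.}\end{cases}$$
The elements $x_i$ commute because $m$ is even.
If $\prod_ix_i^{s_i}=1$, then conjugation by $g_{i+1}$ gives $x_i^{2s_i}=1$, hence $s_i=0$.
We are thus in the setting of Section~\ref{Sect2}, and $\Ac$ is a domain.
These assumptions remain in force until the end of the proof of Theorem~\ref{general}.

Let $W$ be the finite set of all products of at most $n$ factors from $\{g_i,\,1-g_i\mid 1\le i\le n\}$, including the empty product.
The next lemma uses the identity from Brauer's proof of the Cartan--Brauer--Hua theorem \cite{Br49}.

\begin{lemma}\label{CBH}
If $c,e\in\Ac$ are not central, then there is $w\in W$ for which $wew^{-1}$ does not commute with $c$.
\end{lemma}

\begin{proof}
Let $g$ be one of the $g_i$, and suppose that $h\in\Ac$ does not commute with $g$.
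Put $h_1:=ghg^{-1}$ and $h_2:=(1-g)h(1-g)^{-1}$. Then
$$h-h_2=(h_1-h_2)g.$$
Here $h_1\ne h_2$, since otherwise $h=h_2=h_1$.
If $z$ commutes with $h$, $h_1$ and $h_2$, then $(h_1-h_2)(zg-gz)=0$, so $z$ commutes with $g$.

Let $Z_s$ be the set of elements that commute with $wew^{-1}$ for all $w\in W$ having at most $s$ factors.
We have just shown that if $s<n$ and $g_j\notin Z_s$, then $Z_{s+1}$ commutes with $g_j$.
In that case $g_{j+1}\notin Z_{s+1}$, because $g_{j+1}$ does not commute with $g_j$.
Since $e$ is not central, there is $i$ with $g_i\notin Z_0$.
By induction, $Z_n$ commutes with $g_i,g_{i+1},\dots,g_{i+n-1}$, so $Z_n$ is central.
Hence $c\notin Z_n$.
\end{proof}

\begin{lemma}\label{central}
Let $c,e\in\Bc_N^\times$, where $e$ is conjugate in $\Ac$ to an element of $k(g_i)$ for some $i$.
If $[c,e]$ is central and lies in $K_\pi(1)$ for some $\pi\in\Pc_N$, then $[c,e]=1$.
\end{lemma}

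\begin{proof}
Put $\lambda:=[c,e]$.
The field $k(g_i)$ is a finite extension of the central subfield $k(x_i+x_i^{-1})$ of $\Ac$.
So $e$ is a root of a nonzero polynomial with central coefficients.
Its conjugates $c^jec^{-j}=\lambda^je$ are roots of the same polynomial, and they lie in the commutative domain generated by $e$ and the center.
Therefore $\lambda$ has finite order $s$.

Suppose that $s>1$. Then $1+\lambda+\cdots+\lambda^{s-1}=0$.
Since $\lambda-1\in\pi\Oc_\pi$, we get $s\in\pi\Oc_\pi$, that is, $s=0$ in $k$.
Then $p:=\chr k$ is positive and divides $s$, and $(\lambda^{s/p}-1)^p=0$.
This forces $\lambda^{s/p}=1$, which contradicts the definition of $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
Put $L:=n2^{2n+1}$ and $r:=L+2n^2$, and choose $f$ and $N$ as in Proposition~\ref{prouhet}.
For $i=1,\dots,n$ define
$$e_i:=x_i^N,\qquad e_{n+i}:=f(g_i).$$
None of these elements is central.
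Indeed, $g_{i+1}$ inverts $e_i$.
Moreover $f(g_i)=\varphi+\psi g_i$ with $\varphi,\psi\in k(g_i^2)$ and $\psi\ne0$, and $x_{i-1}$ commutes with $\varphi$ and $\psi$ but not with $g_i$.

For any $w_2,\dots,w_{2n}\in W$ put
$$c_1:=\hat e_1:=e_1,\qquad \hat e_s:=w_se_sw_s^{-1},\qquad c_s:=[c_{s-1},\hat e_s]\quad(2\le s\le2n).$$
The first two steps below use only Lemmas \ref{comm} and \ref{blocks}, and they hold for every choice of the elements $w_s$.

Step 1: Let $\pi=\Phi_d(x_i)\in\Pc_N$ with $d>1$.
Then $W\subseteq K_\pi(0)$.
Hence $\hat e_s\in K_\pi(0)$ for $s\ne n+i$, and in addition $\hat e_i\in K_\pi(1)$ and $\ell_\pi(\hat e_{n+i})\le1$.
It follows successively that $c_s\in K_\pi(0)$ for $s<i$, that $c_s\in K_\pi(1)$ for $i\le s<n+i$, and that $c_s\in K_\pi(0)$ for $s\ge n+i$.

Step 2: Let $\pi=x_i-1$.
Then $\ell_\pi\le n$ on $W$, and every $e_s$ lies in $K_\pi(0)$.
Hence $\ell_\pi(\hat e_s)\le2n$ and $\ell_\pi(c_s)\le2\ell_\pi(c_{s-1})+4n$, which gives
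$$\ell_\pi(c_s)\le4n(2^{s-1}-1)\le L\qquad(1\le s\le2n).$$
Since $\hat e_{n+i}\in K_\pi(r-n)$, we obtain $c_{n+i}\in K_\pi(2n^2-n)$.
At most $n-1$ commutators follow, and each lowers the order of congruence by at most $2n$.
Thus $c_s\in K_\pi(n)\subseteq K_\pi(1)$ for all $s\ge n+i$.

Step 3: We choose the $w_s$ inductively so that no $c_s$ is central.
If $c_{s-1}$ is not central, then Lemma~\ref{CBH} provides $w_s$ with $c_s\ne1$.
We have $c_s\in K_\pi(1)$ for $\pi=\Phi_N(x_1)$ if $s\le n$, and for $\pi=x_1-1$ if $s>n$.
So $c_s$ is not central, by Lemma~\ref{central}.

Step 4: By Steps 1--2 and Lemma~\ref{glue}, the element $u:=c_{2n}$ is a unit of $R[G]$, and $u\ne1$ by Step~3.
Suppose that $u=cg$ with $c\in R^\times$ and $g\in G$.
By Step~2, all coefficients of $u-1$ vanish when we set $x_1=1$.
This forces $g\in M$, and then $c=1$ and $g\in\langle x_1\rangle$.
In the same way $g\in\langle x_2\rangle$.
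Thus $u=1$, a contradiction.
\end{proof}

Recall that a group has the \emph{unique product property} if, for any two nonempty finite subsets $X$ and $Y$, some element of $XY$ can be written in exactly one way as the product of an element of $X$ and an element of $Y$.

\begin{corollary}
A group that satisfies the hypotheses of Theorem~\ref{general} does not have the unique product property.
\end{corollary}

\begin{proof}
The group algebra over a field of a group with that property has only trivial units \cite{St80}.
\end{proof}

\subsection*{Examples}

\begin{example}\label{cyclic}
Let $n\ge2$ and let $m_1,\dots,m_n$ be positive even integers, with indices taken modulo $n$.
Let $G_i$ be the semidirect product of the free abelian group on $\{x_j\mid j\ne i\}$ by an infinite cyclic group $\langle g_i\rangle$, where $g_i$ inverts $x_{i-1}$ and fixes the other generators.
Putting $x_i:=g_i^{m_i}$, we obtain a copy of $M=\langle x_1,\dots,x_n\rangle\simeq\ZZ^n$ in each $G_i$.
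The free product of $G_1,\dots,G_n$ amalgamated along $M$ is torsion-free, and Theorem~\ref{general} applies to it with $m=m_1\cdots m_n$.

For $n=2$ these are the groups
$$\langle a,b\mid ba^{m_1}b^{-1}=a^{-m_1},\ ab^{m_2}a^{-1}=b^{-m_2}\rangle.$$
The choice $(m_1,m_2)=(2,2^s)$ gives the groups of Carter \cite{Ca14}, who proved that they lack the unique product property and that they do not contain $P$ if $s>1$.
All of them violate the unit conjecture over $\ZZ$ and over every field.
\end{example}

\begin{remark}
Our method needs the hypersurfaces that carry the poles to be invariant, which is why we required the cyclic groups $\langle g_i^m\rangle$ to be normal.
It therefore says nothing about torsion-free crystallographic groups whose holonomy group has odd order.
We do not know whether any of these has a nontrivial unit in its integral group ring.
\end{remark}

\begin{thebibliography}{Con63}

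\bibitem[Ba91]{Ba91}
A.~Bak, Nonabelian $K$-theory: the nilpotent class of $K_1$ and general stability.
\textit{$K$-Theory} \textbf{4} (1991), 363--397.

\bibitem[BB15]{BB15}
I.~Belti\c t\u a, D.~Belti\c t\u a, $C^*$-dynamical systems of solvable Lie groups.
Preprint, arXiv, December 2015.

\bibitem[Br49]{Br49}
R.~Brauer, On a theorem of H.~Cartan.
\textit{Bull. Amer. Math. Soc.} \textbf{55} (1949), 619--620.

\bibitem[Ca14]{Ca14}
W.~Carter, New examples of torsion-free non-unique product groups.
\textit{J. Group Theory} \textbf{17} (2014), 445--464.

\bibitem[Co60]{Co60}
P.~M.~Cohn, On the free product of associative rings. II. The case of (skew) fields.
\textit{Math. Z.} \textbf{73} (1960), 433--456.

\bibitem[Con63]{Con63}
I.~G.~Connell, On the group ring.
\textit{Canad. J. Math.} \textbf{15} (1963), 650--685.

\bibitem[CP13]{CP13}
D.~A.~Craven, P.~Pappas, On the unit conjecture for supersoluble group algebras.
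\textit{J. Algebra} \textbf{394} (2013), 310--356.

\bibitem[Ga21]{Ga21}
G.~Gardam, A counterexample to the unit conjecture for group rings.
\textit{Ann. of Math. (2)} \textbf{194} (2021), 967--979.

\bibitem[Ga23]{Ga23}
G.~Gardam, Non-trivial units of complex group rings.
Preprint arXiv:2312.05240.

\bibitem[Hi40a]{Hi40a}
G.~Higman, \textit{Units in group rings}.
D.Phil. thesis, University of Oxford, 1940.

\bibitem[Hi40b]{Hi40b}
G.~Higman, The units of group-rings.
\textit{Proc. London Math. Soc. (2)} \textbf{46} (1940), 231--248.

\bibitem[Ka70]{Ka70}
I.~Kaplansky, ``Problems in the theory of rings'' revisited.
\textit{Amer. Math. Monthly} \textbf{77} (1970), 445--454.

\bibitem[Mu21]{Mu21}
A.~G.~Murray, More counterexamples to the unit conjecture for group rings.
Preprint arXiv:2106.02147.

\bibitem[OA26]{OA26}
OpenAI, A torsion-free group algebra with zero divisors.
Preprint, September 2026, \texttt{github.com/openai/math}.

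\bibitem[Pa77]{Pa77}
D.~S.~Passman, \textit{The algebraic structure of group rings}.
Wiley-Interscience, New York, 1977.

\bibitem[Pr88]{Pr88}
S.~D.~Promislow, A simple example of a torsion-free, non unique product group.
\textit{Bull. London Math. Soc.} \textbf{20} (1988), 302--304.

\bibitem[Pro51]{Pro51}
E.~Prouhet, M\'emoire sur quelques relations entre les puissances des nombres.
\textit{C. R. Acad. Sci. Paris} \textbf{33} (1851), 225.

\bibitem[St80]{St80}
A.~Strojnowski, A note on u.p. groups.
\textit{Comm. Algebra} \textbf{8} (1980), 231--234.

\bibitem[Su77]{Su77}
A.~A.~Suslin, On the structure of the special linear group over polynomial rings.
\textit{Math. USSR-Izv.} \textbf{11} (1977), 221--238.

\end{thebibliography}

\end{document}
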